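\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\FillRad}{\mathrm{FillRad}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[VOLUME AND CLOSED GEODESICS]{Volume and closed geodesics in spheres and simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n \geq 4$, we construct Riemannian metrics on the $n$-sphere in which every closed geodesic is longer than $1$ and all unit balls have arbitrarily small volume. Consequently, the filling radius, which bounds the length of the shortest closed geodesic on surfaces and on essential manifolds, does not do so on these spheres. We also show that the lower bound for total volume proposed by Gromov fails for simply connected manifolds in every dimension $n \geq 10$.
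\end{abstract}

\maketitle

\section{Introduction}

This paper is mainly devoted to the following result, which says that a sphere can be collapsed everywhere and still have no short closed geodesic.

\begin{theorem}\label{main theorem}
For each $n \geq 4$ and $\delta > 0$, there is a smooth Riemannian metric on $S^n$ in which every closed geodesic has length greater than $1$ and
\[
\Vol \, B(p,\rho) \leq \delta \rho^n \qquad \textrm{for all } p \in S^n \textrm{ and all } \rho \geq 1.
\]
\end{theorem}

Closed geodesics are nonconstant and periodic, but they need not be simple. We write $\Lambda(g)$ for the least length of a closed geodesic of a metric $g$. Gromov asked in \cite[p.~135]{Gromov1983} whether all metrics on a closed $n$-manifold $M$ satisfy
\begin{equation}\label{gromov question}
\Vol(M,g) \geq c \, \Lambda(g)^n
\end{equation}
for some $c > 0$. In the survey of Croke and Katz \cite{CrokeKatz2003}, $c$ is allowed to depend on $M$. Gromov proved \eqref{gromov question} for essential manifolds, Croke \cite{Croke1988} proved it for the $2$-sphere, and Treibergs \cite{Treibergs1985} and Croke \cite{Croke1988} proved it for convex hypersurfaces. On the $3$-sphere, Croke \cite{Croke2002} proved the weaker inequality in which $\Lambda(g)$ is replaced by its minimum with the displacement of an involution. Dibble and Hoisington \cite{DibbleHoisington2026}, whose work on the parallel problem for displacement was our starting point, record \eqref{gromov question} as open for spheres of dimension $n \geq 3$.
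\smallskip

The standard approach to \eqref{gromov question} is to look for the stronger inequality
\begin{equation}\label{fillrad question}
\Lambda(g) \leq C \, \FillRad(M,g).
\end{equation}
The filling radius is at most $C_n \Vol(M,g)^{1/n}$ \cite{Gromov1983} and at most a third of the diameter \cite{Katz1983}, so \eqref{fillrad question} would bound $\Lambda(g)$ in terms of either. It holds for essential manifolds \cite{Gromov1983} and, by work of Sabourau \cite{Sabourau2004a}, for the $2$-sphere. It holds on every closed manifold if closed geodesics are replaced by geodesic loops \cite{Sabourau2004b} or by stationary $1$-cycles \cite{NabutovskyRotman2004}. Theorem \ref{main theorem} shows that this approach cannot succeed for spheres of dimension at least four.

\begin{corollary}\label{fillrad corollary}
For each $n \geq 4$, there are metrics $g$ on $S^n$ with $\Lambda(g) > 1$ whose filling radius and Urysohn $(n-1)$-width are arbitrarily small. In particular, \eqref{fillrad question} fails on $S^n$ for every constant $C$.
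\end{corollary}

Our second result concerns total volume. It shows that no hypothesis on the fundamental group alone, including its triviality, implies \eqref{gromov question}.

\begin{theorem}\label{volume theorem}
Let $n \geq 10$, and let $G$ be a finitely presented group, possibly trivial. There is a closed, connected $n$-manifold $N$ with $\pi_1(N) \cong G$ that carries smooth metrics with $\Lambda \geq 1$, uniformly bounded diameter, and arbitrarily small volume.
\end{theorem}

Both proofs collapse $2$-tori. The area of a flat torus is independent of its shape, so the shape can vary while the area stays small. We let it vary over a surface in such a way that the length of a homotopy class of loops in the torus has no critical point while that length is small. On the sphere, the short classes are sorted into two families by the sign of their slope. Each family shrinks toward one pole and becomes long before it can reach the other. This removes the short closed geodesic that a minimax argument would otherwise find between the poles. For Theorem \ref{volume theorem}, we use tori with monodromy over a hyperbolic surface of finite area. Monodromy forces an infinite fundamental group, which we kill by arranging for two such collapses to take over from one another.
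\smallskip

The metrics in Theorem \ref{main theorem} are stretched by factors that we do not control, and we obtain no bound on their total volume. The manifolds in Theorem \ref{volume theorem} are not spheres (Remark \ref{not spin}). We therefore leave the following unanswered.

\begin{question}
Does \eqref{gromov question} hold on $S^n$ for $n \geq 3$? Does \eqref{fillrad question} hold on $S^3$?
\end{question}

Several earlier constructions are related to ours. Alshawa and Cheng \cite{AlshawaCheng2025} found $3$-spheres of small volume and diameter that cannot be swept out by short closed curves; this obstructs one way of finding short closed geodesics but does not exclude them. The analogue of \eqref{gromov question} for contact forms was disproved by Abbondandolo, Bramham, Hryniewicz, and Salom\~{a}o \cite{ABHS2018} and, in all dimensions, by Sa\u{g}lam \cite{Saglam2018}, using Reeb flows that are not required to be geodesic flows. Shearing tori to make cycles large at little cost in volume is the idea behind Gromov's examples of systolic freedom \cite{Gromov1996}. The homogeneous metric in Section \ref{monodromy} is that of the four-dimensional geometry $F^4$ \cite{Wall1986}, and the gluing in Section \ref{main results} imitates the way Cheeger and Gromov \cite{CheegerGromov1986} combine commuting local circle actions.
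\smallskip

\noindent \textbf{Organization of the paper.} Section \ref{slow} reduces Theorem \ref{main theorem} to finding a suitable one-parameter family of metrics on $S^3$, and Section \ref{shear} constructs that family. Section \ref{monodromy} constructs the building block for Theorem \ref{volume theorem} and is independent of Sections \ref{slow} and \ref{shear}. The results stated above are proved in Section \ref{main results}.
\smallskip

\noindent \textbf{Notation.} All metrics and families of metrics are smooth. The unit round metric on a sphere is $g_{\mathrm{rd}}$, and $T^2 = \real^2/\Z^2$ has coordinates $(v,w)$. A dot denotes differentiation along a curve. In Sections \ref{slow} and \ref{shear}, closed geodesics are parametrized by $\real/\Z$. We often use the fact that a $1$-Lipschitz function varies by at most $L/2$ on a closed curve of length $L$.

\section{When a family of metrics varies slowly}\label{slow}

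In this section, we turn a one-parameter family of metrics on $S^m$ into a metric on $S^{m+1}$ with no short closed geodesics. The members of the family may have many short closed geodesics, provided each of them changes length to first order as the parameter varies.

\begin{definition}\label{definitions}
Let $(h_r)$ be a family of metrics on a closed manifold. The \textbf{drift} of a closed geodesic $c$ of $h_r$ is
\[
D_r(c) = \int_0^1 (\partial_r h_r)(\dot c, \dot c).
\]
A family $(h_r)_{r \in [-2,2]}$ is \textbf{sorting} if, for every $r$ and every closed geodesic $c$ of $h_r$ of length at most $2$, one has $D_r(c) \neq 0$ and, when $|r| \geq 1$, also $r D_r(c) < 0$.

A metric on an $m$-manifold is \textbf{$\delta$-thin} if every ball of radius $\rho \geq 1$ has volume at most $\delta \rho^m$.
\end{definition}

\noindent If $h$ is $\delta$-thin, then $\lambda^2 h$ is $\delta$-thin for $0 < \lambda \leq 1$, and $4h$ is $2^m\delta$-thin.

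\begin{lemma}\label{limit lemma}
Let $M$ be a closed manifold, and let $(g^j_x)_{x \in \real}$ be families of metrics on $M$ that converge to a family $(g_x)_{x \in \real}$, smoothly on compact subsets of $\real \times M$. Let $R_j \to \infty$, and let $(x_j,c_j)$ be a closed geodesic of $R_j^2 dx^2 + g^j_x$ of length at most $\ell$. Suppose the functions $x_j$ are uniformly bounded. Then, along a subsequence, $x_j$ converges uniformly to a constant $x_*$, and $c_j$ converges in $C^1$ to a closed geodesic of $g_{x_*}$ that has length at most $\ell$ and drift zero.
\end{lemma}

\begin{proof}
The function $x_j$ varies by at most $\ell/R_j$, so we may suppose that it converges uniformly to a constant $x_*$. In the coordinate $t = R_j(x - x_j(0))$, the metrics converge smoothly on compact sets to the product $dt^2 + g_{x_*}$. The geodesics start on $\{0\} \times M$ with speed at most $\ell$. Along a subsequence, their initial vectors converge, so they converge in $C^1$ to a periodic solution of the geodesic equation of the product.

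This limit is not constant. Indeed, each point of the product has a neighborhood carrying a function whose Hessian is positive definite for all large $j$, and such a neighborhood contains no closed geodesic. The limit is therefore of the form $(0,c)$, where $c$ is a closed geodesic of $g_{x_*}$. Finally, the geodesic equation in the $x$-direction is
\[
2R_j^2 \ddot x_j = (\partial_x g^j_x)(\dot c_j,\dot c_j).
\]
The right-hand side thus has integral zero, and this passes to the limit.
\end{proof}

\begin{lemma}\label{cap lemma}
Let $f$ be a smooth function on $(T_0,T]$ with $f' < 0$ and $f(t) = T - t$ near $T$. Then, the smooth metric $dt^2 + f(t)^2 g_{\mathrm{rd}}$ on an open ball centered at $t = T$ has no closed geodesics.
\end{lemma}

\begin{proof}
The function $\int_t^T f$ is smooth on the ball, and its Hessian is $-f'$ times the metric. It is therefore strictly convex along every nonconstant geodesic.
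\end{proof}

\begin{proposition}\label{suspension}
If $S^m$ carries a sorting family of $\delta$-thin metrics, then $S^{m+1}$ carries a $3\delta$-thin metric with $\Lambda > 1$.
\end{proposition}

\begin{proof}
Let $(h_r)$ be the family. We first extend it by shrinking both of its ends. Choose a smooth, odd function $\sigma$ with $\sigma(x) = x$ on $[0,1]$, $\sigma' > 0$ on $[0,2)$, and $\sigma = 2$ on $[2,\infty)$. Let $(k_x)_{x \in \real}$ be a family with $k_x = h_{\sigma(x)}$ for $|x| \leq 3$ and $k_x = g_{\mathrm{rd}}$ for $|x| \geq 4$. Set
\[
g_x = \lambda(x)^2 k_x,
\]
where $\lambda : \real \to (0,1]$ is smooth and even, $\lambda = 1$ on $[0,1]$, $\lambda' < 0$ on $(1,\infty)$, and $\lambda(2) \geq \frac12$. We take $\lambda(3)$ so small that $\Vol(S^m,g_x) \leq \delta$ for $|x| \geq 3$. We take $-\lambda'/\lambda$ so large on $[3,4]$ that $x \, \partial_x g_x$ is negative definite for $3 \leq |x| \leq 4$. Then, every $g_x$ is $\delta$-thin, and $x \, \partial_x g_x$ is negative definite for all $|x| \geq 2$.

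In the family $(g_x)$, every closed geodesic $c$ of length at most $1$ has nonzero drift. This is clear for $|x| \geq 2$. For $|x| < 2$, $c$ is a closed geodesic of $h_{\sigma(x)}$ of length at most $2$, and its drift in $(g_x)$ is
\[
2\lambda\lambda' \int_0^1 h_{\sigma(x)}(\dot c,\dot c) + \lambda^2 \sigma' D_{\sigma(x)}(c).
\]
For $|x| \leq 1$, the first term vanishes and the second does not. For $1 < |x| < 2$, both terms have the sign of $-x$.
\smallskip

Given $R \geq 1$, let $T = 5R+1$. Extend $f(t) = \lambda(t/R)$ smoothly from $[4R,5R]$ to $[4R,T]$, with $f' < 0$ and $f(t) = T-t$ near $T$. Define
\[
G_t = g_{t/R} \quad \textrm{for } |t| \leq 5R, \qquad G_t = f(|t|)^2 g_{\mathrm{rd}} \quad \textrm{for } 4R \leq |t| \leq T.
\]
Then, $dt^2 + G_t$ is a smooth metric on the standard sphere $S^{m+1}$, with poles at $t = \pm T$. A closed geodesic of length at most $1$ lies either in $\{|t| > 4R\}$ or in $\{|t| < 5R\}$. Lemma \ref{cap lemma} excludes the first possibility, and Lemma \ref{limit lemma} excludes the second for all sufficiently large $R$.
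\smallskip

It remains to estimate the volume of a ball of radius $\rho \geq 1$ centered at a point $(t_0,p)$. The ball lies in the slab $|t-t_0| \leq \rho$. The volumes of the metrics $G_t$ are bounded independently of $R$, so there is $\rho_0$, also independent of $R$, such that the slab has volume at most $3\delta\rho^{m+1}$ whenever $\rho \geq \rho_0$.

Suppose $1 \leq \rho \leq \rho_0$ and $R > 2\rho_0$. If the slab lies in $\{|t| \geq 4R\}$, its volume is at most $2\rho\delta$. Otherwise, it lies in $\{|t| \leq 5R\}$, and $\kappa^{-2} G_{t_0} \leq G_t \leq \kappa^2 G_{t_0}$ throughout it. Here, $\kappa \geq 1$ tends to $1$ as $R \to \infty$, uniformly in $t_0$. The ball is then contained in the product of $[t_0-\rho,t_0+\rho]$ with the $G_{t_0}$-ball of radius $\kappa\rho$ about $p$, so its volume is at most $2\kappa^{2m}\delta\rho^{m+1}$. This is at most $3\delta\rho^{m+1}$ for large $R$.
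\end{proof}

\begin{corollary}\label{induction}
If $S^m$ carries a $\delta$-thin metric $h$ with $\Lambda(h) > 1$, then $S^{m+1}$ carries a $(3 \cdot 2^m\delta)$-thin metric with $\Lambda > 1$.
\end{corollary}

\begin{proof}
The metric $4h$ has no closed geodesic of length at most $2$, so the constant family $h_r = 4h$ is sorting.
\end{proof}

\section{When thin tori are sheared}\label{shear}

The purpose of this section is to prove the following result.

\begin{proposition}\label{sorting proposition}
For every $\delta > 0$, $S^3$ carries a sorting family of $\delta$-thin metrics.
\end{proposition}

The metrics consist of two solid tori joined by a long neck, whose cross-sections are flat tori of small area. The parameter $r$ shears these tori. In the neck, the short closed geodesics of one slope get shorter as $r$ increases, and those of the opposite slope get longer.
\smallskip

Fix $\eps \in (0,1)$. Choose $a > 0$ and then $b > 0$ so that
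\begin{equation}\label{constants}
\eps^2 e^a > 2, \qquad \eps^2 e^b > 4\cosh(2a).
\end{equation}
Choose $b' > b$ and a smooth, even function $\chi : \real \to [0,1]$ with $\chi = 1$ on $[0,b]$, $\chi = 0$ on $[b',\infty)$, and $2a|\chi'| < 1$. For $r \in [-2,2]$ and $s \in \real$, set $\varphi = a r \chi(s)$, and define a flat metric on $T^2$ by
\[
Q_{r,s} = \eps^2 \big[ \cosh\varphi \, (e^{-s} dv^2 + e^{s} dw^2) - 2\sinh\varphi \, dv \, dw \big].
\]
Each of these tori has area $\eps^2$. We regard $Q_{r,s}$ also as a quadratic form on $\real^2$.

\begin{lemma}\label{lattice lemma}
Suppose $z \in \Z^2 \setminus \{0\}$ satisfies $Q_{r,s}(z) \leq 4$ and $\partial_s Q_{r,s}(z) = 0$. Then, $\partial_r Q_{r,s}(z) \neq 0$. If $|r| \geq 1$, then $r \, \partial_r Q_{r,s}(z) < 0$.
\end{lemma}

\begin{proof}
Write $z = (z_1,z_2)$, and suppose first that $s \geq b$. Completing the square gives $Q_{r,s}(z) \geq \eps^2 e^s z_2^2/\cosh\varphi$, so $z_2 = 0$ by \eqref{constants}. But then
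\[
\partial_s \log Q_{r,s}(z) = -1 + a r \chi'(s) \tanh\varphi < 0,
\]
contrary to the hypothesis. The case $s \leq -b$ is symmetric. Thus, $|s| < b$, and $\varphi = ar$ near $s$.

The equation $\partial_s Q_{r,s}(z) = 0$ now says that $e^{-s}z_1^2 = e^s z_2^2$. Both sides are therefore equal to $|z_1z_2|$, which is at least $1$. If $\nu = \pm 1$ is the sign of $z_1z_2$, then
\[
Q_{r,s}(z) = 2\eps^2 |z_1z_2| e^{-\nu a r}, \qquad \partial_r Q_{r,s}(z) = -\nu a \, Q_{r,s}(z) \neq 0.
\]
If $|r| \geq 1$ and $\nu r < 0$, the first formula gives $Q_{r,s}(z) \geq 2\eps^2 e^a > 4$. So $\nu r > 0$ when $|r| \geq 1$, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sorting proposition}]
Choose $\eps \in (0,1)$ with $4\eps^2 \leq \delta$. For $R > 1$, let $T = R(b'+1)+1$. We define $h_r$ on $[-T,T] \times T^2$. On the neck $\{|t| \leq R(b'+1)\}$, set
\[
h_r = dt^2 + Q_{r,t/R}.
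\]
On the part of the neck where $t \geq Rb'$, this is independent of $r$ and has the form
\begin{equation}\label{solid torus}
dt^2 + V(t)^2 dv^2 + W(t)^2 dw^2,
\end{equation}
with $V = \eps e^{-t/(2R)}$ and $W = \eps e^{t/(2R)} > 2$. Extend $V$ and $W$ smoothly up to $t = T$ so that $V' < 0$, $W' \geq 0$, and $VW \leq 2\eps^2$, with $V = 2\pi(T-t)$ and $W$ constant near $T$. Then, \eqref{solid torus} is a smooth metric on a solid torus, in which the $v$-circles close up at $t = T$. Treat the other end in the same way, using the symmetry $(t,v,w) \mapsto (-t,w,v)$, so that the $w$-circles close up at $t = -T$.

The result is a family of smooth metrics on $S^3$. Each level set of $t$ has area at most $2\eps^2$, so a ball of radius $\rho$ has volume at most $4\eps^2\rho$. The metrics are therefore $\delta$-thin.
\smallskip

The solid torus $\{t > Rb'\}$ contains no closed geodesic of length at most $2$. To see this, note that $W^2\dot w$ is constant along any geodesic there. If this constant is nonzero, a closed geodesic winds at least once in the $w$-direction, and its length exceeds $2$ because $W > 2$. If it is zero, the geodesic lies in a disk with metric $dt^2 + V^2dv^2$, and Lemma \ref{cap lemma} applies. The same holds for $\{t < -Rb'\}$. Since $R > 1$, every closed geodesic of $h_r$ of length at most $2$ lies in the neck.
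\smallskip

Suppose the family fails to be sorting for a sequence $R_j \to \infty$. Choose $r_j$ and a closed geodesic $\gamma_j$ of $h_{r_j}$ of length at most $2$ that violates Definition \ref{definitions}, and pass to a subsequence with $r_j \to r$. In the coordinate $s = t/R_j$, the metric on the neck is $R_j^2 ds^2 + Q_{r_j,s}$. We apply Lemma \ref{limit lemma} with $M = T^2$. Along a subsequence, the $s$-component of $\gamma_j$ converges to a constant $s$, and its $T^2$-component converges in $C^1$ to a closed geodesic of the flat metric $Q_{r,s}$. This geodesic has constant velocity $z \in \Z^2 \setminus \{0\}$, with $Q_{r,s}(z) \leq 4$ and $\partial_s Q_{r,s}(z) = 0$. By the $C^1$ convergence,
\[
D_{r_j}(\gamma_j) \to \partial_r Q_{r,s}(z).
\]
Lemma \ref{lattice lemma} shows that $D_{r_j}(\gamma_j) \neq 0$ for large $j$. The violation must then be that $|r_j| \geq 1$ and $r_j D_{r_j}(\gamma_j) > 0$. In the limit, $|r| \geq 1$ and $r \, \partial_r Q_{r,s}(z) \geq 0$, which contradicts Lemma \ref{lattice lemma}.
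\end{proof}

\section{When thin tori have monodromy}\label{monodromy}

In this section, we construct a closed $4$-manifold $M$ with metrics $g_\eps$, $0 < \eps \leq 1$, whose volume tends to zero with $\eps$. This manifold has infinite fundamental group and serves as a building block. The property needed for Theorem \ref{volume theorem} is Proposition \ref{robust}, in which $\eps$ is allowed to vary arbitrarily over a second manifold.
\smallskip

Let $\Hyp = \{\tau = x+iy : y > 0\}$. The group $SL_2(\real)$ acts on $\Hyp \times \real^2$ by
\[
\begin{pmatrix} a & b \\ c & d \end{pmatrix} (\tau,v,w) = \Big( \frac{a\tau+b}{c\tau+d}, \, av - bw, \, -cv+dw \Big).
\]
This action divides $v + \tau w$ by $c\tau+d$ and $y$ by $|c\tau+d|^2$. For every $\eps$, it therefore preserves the metric
\begin{equation}\label{homogeneous}
\frac{dx^2+dy^2}{y^2} + \eps^2 \Big[ \frac{(dv + x\,dw)^2}{y} + y \, dw^2 \Big].
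\end{equation}

Let $\Gamma$ be the group of matrices in $SL_2(\Z)$ congruent to the identity modulo $3$. We use the following classical facts. The group $\Gamma$ is normal in $SL_2(\Z)$ and acts freely on $\Hyp$. The quotient is a sphere with four cusps and has area $4\pi$. The cusps have disjoint neighborhoods, permuted transitively by $SL_2(\Z)$, one of which is the quotient of $\{y > 1\}$ by $x \mapsto x+3$.

Define $t(\tau)$ to be the maximum of $\log \mathrm{Im}(\gamma\tau)$ over $\gamma \in SL_2(\Z)$. This function is $1$-Lipschitz and equals $\log y$ when $y \geq 1$. In the torus bundle $E = \Gamma \backslash (\Hyp \times T^2)$, the set $\{t > 0\}$ has four components, which we call the \textbf{ends}. Using $SL_2(\Z)$, we give each end coordinates $(t,x,v,w)$, subject to
\[
(t,x,v,w) \sim (t, \, x+3, \, v-3w, \, w).
\]
The form $\theta = dv + x\,dw$ and the circle action generated by $\partial_v$ are well defined on each end.

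Let $M$ be obtained from $\{t \leq 3\} \subset E$ by collapsing each $v$-circle in $\{t = 3\}$ to a point. With $\zeta = (3-t)e^{2\pi i v}$, each end becomes the quotient of $\{|\zeta| < 3\} \times \real^2$ by the transformations
\begin{equation}\label{deck}
(\zeta,x,w) \mapsto (\zeta,x,w+1), \qquad (\zeta,x,w) \mapsto (e^{-6\pi i w}\zeta, \, x+3, \, w).
\end{equation}
This is a disk bundle over the torus $\{\zeta = 0\}$, which we call its \textbf{core}. Thus, $M$ is a closed, connected, orientable $4$-manifold.
\smallskip

Fix smooth functions $A$, $V_1$, and $\beta$ on $[0,3]$ with the following properties:
\begin{itemize}
\item $A$ is nonincreasing, $A = e^{-t}$ on $[0,1]$, and $A = \frac13$ on $[2,3]$;
\item $V_1' < 0$, $V_1 = e^{-t/2}$ on $[0,1]$, and $V_1 = 2\pi(3-t)$ near $3$;
\item $\beta$ is nondecreasing, $\beta = 0$ on $[0,1]$, $\beta < 1$ on $[0,2)$, and $\beta = 1$ on $[2,3]$.
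\end{itemize}
For $0 < \eps \leq 1$, set
\[
V_\eps = V_1 \Big( 1 + (\eps^{-2}-1)\frac{V_1^2}{A} \Big)^{-1/2}, \qquad W_\eps = (1-\beta)\eps e^{t/2} + 3\beta.
\]
Define $g_\eps$ by \eqref{homogeneous} on $\{t < 1\}$ and by
\begin{equation}\label{end metric}
g_\eps = dt^2 + A^2 dx^2 + W_\eps^2 dw^2 + V_\eps^2 \theta^2
\end{equation}
on the ends. The two definitions agree on the overlap, where $V_\eps = \eps e^{-t/2}$ and $W_\eps = \eps e^{t/2}$. Since $V_\eps^{-2} = V_1^{-2} + (\eps^{-2}-1)/A$, and since $\eps e^{t/2} < 3$ on $[0,2]$, we have
\begin{equation}\label{profile}
A \geq \tfrac13, \quad V_\eps' < 0, \quad W_\eps' > 0 \textrm{ on } [0,2), \quad W_\eps = 3 \textrm{ on } [2,3], \quad V_\eps \leq \eps \leq W_\eps.
\end{equation}

\begin{lemma}\label{block volume}
The $g_\eps$ form a smooth family of metrics on $M$, with $g_\eps \leq g_1$ and $\Vol(M,g_\eps) \leq 121\eps$.
\end{lemma}

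\begin{proof}
Smoothness needs to be checked only near a core, where $A$ and $W_\eps$ are constant. There,
\[
dt^2 + 4\pi^2|\zeta|^2\theta^2 = |d\zeta + 2\pi i x \zeta \, dw|^2,
\]
the $1$-form $|\zeta|^2\theta$ is smooth, and $V_\eps^2 - 4\pi^2|\zeta|^2$ is $|\zeta|^4$ times a smooth function of $|\zeta|^2$ and $\eps$. Hence, \eqref{end metric} extends to a smooth, positive definite metric. The inequality $g_\eps \leq g_1$ is immediate from the definitions. The set $\{t \leq 0\}$ has volume at most $4\pi\eps^2$, and each end has volume $3\int_0^3 A V_\eps W_\eps \, dt \leq 27\eps$.
\end{proof}

\begin{proposition}\label{robust}
Let $(B,g_B)$ be a Riemannian manifold and $\eps : B \to (0,1]$ a smooth function. Give $B \times M$ the metric $g_B + g_{\eps(b)}$. Then, every closed geodesic of length less than $1$ has constant projection to $M$.
\end{proposition}

\begin{proof}
Parametrize the geodesic by arc length, with period $L < 1$, and let $c$ be its projection to $M$. Along the geodesic, $\eps$ is a periodic function of time, and $c$ solves Hamilton's equations for the time-dependent kinetic energy of $g_\eps$. The function $t$ varies by less than $\frac12$ along $c$, so there are two cases.\\

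\noindent \textit{Case (1): $c$ lies in $\{t < 1\}$.} Every nontrivial element of $\Gamma$ moves each point of $\Hyp$ with $t < 1$ by more than $1$. For a hyperbolic element, the distance is at least $2\,\mathrm{arccosh}\frac32 > 1$. A parabolic element is conjugate under $SL_2(\Z)$ to $x \mapsto x+3k$ with $k \neq 0$. In the corresponding coordinates, the point has $y < e$, so the distance $d$ satisfies $\sinh\frac d2 = \frac{3|k|}{2y} > \frac{3}{2e} > \sinh\frac12$. It follows that $c$ lifts to a path in $\Hyp \times \real^2$ whose $\Hyp$-component is periodic.

Let $\xi,\eta,p,q$ be the momenta conjugate to $x,y,v,w$. The Hamiltonian is
\[
\frac{y^2}{2}(\xi^2+\eta^2) + \frac{1}{2\eps^2}\Big( y p^2 + \frac{(q-xp)^2}{y} \Big),
\]
so $p$ and $q$ are constant. The group $SL_2(\real)$ acts by isometries for all $\eps$ simultaneously, and it is transitive on nonzero covectors $(p,q)$. We may therefore suppose that $p = 0$. Then, $\xi$ is constant, and $\dot x = y^2\xi$ forces $\xi = 0$ by periodicity. Hamilton's equations now give
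\[
(\log y)^{\cdot\cdot} = (y\eta)^{\cdot} = \frac{q^2}{2\eps^2 y}.
\]
Since $y$ is periodic, $q = 0$ and $y$ is constant. All the momenta vanish, so $c$ is constant.\\

\noindent \textit{Case (2): $c$ lies in an end.} Lift $c$ to $\{|\zeta| < 3\} \times \real^2$. A loop that winds in the $x$-direction has length at least $3 \min A = 1$, so $x$ is periodic along the lift. We write $V$ and $W$ for $V_\eps$ and $W_\eps$, and primes denote partial derivatives in $t$. The vector fields $\partial_v$, $\partial_w$, and $\partial_x - w\partial_v$ are Killing fields for every $\eps$. Consequently, the quantities
\[
p = V^2\theta(\dot c), \qquad q = W^2\dot w + xp, \qquad A^2\dot x - wp
\]
are constant, including across the core. With $u = q - xp$, this gives
\begin{equation}\label{conservation}
\dot w = \frac{u}{W^2}, \qquad (A^2\dot x)^{\cdot} = \frac{pu}{W^2}.
\end{equation}
Because the speed is $1$, we also have $|p| \leq V \leq W$ along $c$.

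We claim that $x$ is constant and $pu = 0$. If $p = 0$, then $A^2\dot x$ is constant, hence zero. Suppose $p \neq 0$. Integrating the second equation in \eqref{conservation} over a period shows that the periodic function $u$ vanishes somewhere. Wirtinger's inequality then gives $\int u^2 \leq (L/\pi)^2 \int \dot u^2$. Moreover, $(A^2\dot u)^{\cdot} = -p^2u/W^2$. Multiplying this by $u$ and integrating by parts, we obtain
\[
\frac19 \int \dot u^2 \leq \int A^2\dot u^2 = \int \frac{p^2}{W^2} u^2 \leq \int u^2 \leq \frac{1}{\pi^2}\int \dot u^2.
\]
Thus, $u \equiv 0$ and $x = q/p$, which proves the claim.

Away from the core, the geodesic equation for $t$ now reads
\begin{equation}\label{radial}
\ddot t = \frac{p^2 V'}{V^3} + \frac{u^2 W'}{W^3}.
\end{equation}
If $p \neq 0$, then $c$ avoids the core because $|p| \leq V$. Since $u = 0$, \eqref{profile} and \eqref{radial} give $\ddot t < 0$ everywhere, which is impossible. So $p = 0$ and $u = q$.

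If $q \neq 0$, then $w$ is strictly monotone, and $c$ winds at least once in the $w$-direction. Since $L < 1$ and $W = 3$ on $[2,3]$, $c$ must meet $\{t < 2\}$, and it therefore avoids the core. By \eqref{profile} and \eqref{radial}, $\ddot t$ is nonnegative and somewhere positive, which is again impossible.

Thus, $p = q = 0$, and $x$ and $w$ are constant. If $t \equiv 3$, then $c$ is constant. Otherwise, $t$ attains its minimum at a point off the core. Since $\ddot t = 0$ off the core, $t$ is constant, and $p = 0$ shows that $v$ is constant as well.
\end{proof}

\section{Volume, filling radius, and closed geodesics}\label{main results}

We now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main theorem}]
For $n = 4$, apply Proposition \ref{sorting proposition} with $\delta/3$ in place of $\delta$, and then apply Proposition \ref{suspension}. Since $\delta$ is arbitrary, Corollary \ref{induction} gives the remaining dimensions by induction.
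\end{proof}

Recall that the Urysohn $(n-1)$-width of a space is the infimum, over continuous maps to $(n-1)$-dimensional simplicial complexes, of the largest diameter of a fiber. Corollary \ref{fillrad corollary} follows by way of a theorem of Guth.

\begin{theorem}[Guth \cite{Guth2017}]\label{guth}
For each $n$, there is $\delta_n > 0$ with the following property. If every ball of some radius $\rho$ in a closed Riemannian $n$-manifold has volume less than $\delta_n\rho^n$, then the manifold has Urysohn $(n-1)$-width at most $\rho$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{fillrad corollary}]
Given $\rho \in (0,1)$, apply Theorem \ref{main theorem} with $\delta < \delta_n\rho^n$. Each ball of radius $\rho$ lies in a unit ball, so Theorem \ref{guth} bounds the width by $\rho$. The filling radius is no larger than the width \cite[Appendix 1]{Gromov1983}.
\end{proof}

The idea behind Theorem \ref{volume theorem} is as follows. In a product of two copies of $M$, it is enough for one copy to be collapsed. The other can be returned to the fixed metric $g_1$, after which its fundamental group can be killed by surgery without regard to the tori. We do this to each copy, at opposite ends of a neck.

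\begin{proof}[Proof of Theorem \ref{volume theorem}]
Let $M$ and $g_\eps$ be as in Section \ref{monodromy}, and let $S = S^{n-9}$, which is connected because $n \geq 10$. The manifold $M \times D^{n-8}$ is orientable and has dimension $n - 4 \geq 6$. Surgery on finitely many circles in its interior therefore produces a simply connected compact manifold $B_0$ with boundary $M \times S$. Let $B_1$ be the interior connected sum of $B_0$ with a closed $(n-4)$-manifold whose fundamental group is $G$. Then, $\pi_1(B_1) \cong G$, and the inclusion of $\partial B_1$ is trivial on fundamental groups. Define
\[
N = (M \times B_0) \, \cup \, \big( M \times M \times S \times [-2,2] \big) \, \cup \, (B_1 \times M).
\]
Here, $(m_1,m_2,z,-2)$ is identified with $(m_1,(m_2,z)) \in M \times \partial B_0$, and $(m_1,m_2,z,2)$ is identified with $((m_1,z),m_2) \in \partial B_1 \times M$.

The middle piece has fundamental group $\pi_1(M) \times \pi_1(M) \times \pi_1(S)$. An element $(\alpha_1,\alpha_2,\omega)$ maps to $\alpha_1 \in \pi_1(M)$ in the first piece and to $(1,\alpha_2) \in G \times \pi_1(M)$ in the last. By van Kampen's theorem, both copies of $\pi_1(M)$ are killed, and $\pi_1(N) \cong G$.
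\smallskip

Fix metrics on $B_0$ and $B_1$ that, near the boundary, are products of an interval with $g_1 + g_{\mathrm{rd}}$. Let $B_i^+$ be the complete manifold obtained by attaching a half-infinite product cylinder to $B_i$. It has positive injectivity radius, so there is $\ell \in (0,1]$ such that neither $B_0^+$ nor $B_1^+$ has a closed geodesic of length less than $\ell$.

Given $\eps \in (0,1]$, choose a smooth function $\sigma : [-2,2] \to [\eps,1]$ with $\sigma = \eps$ on $[-2,0]$ and $\sigma = 1$ on $[1,2]$. Give the two outer pieces of $N$ their product metrics, with $g_\eps$ on the factor $M$. Give the middle piece the metric
\[
g_{\sigma(r)} + g_{\sigma(-r)} + g_{\mathrm{rd}} + dr^2.
\]
These fit together to a smooth metric $\widehat g_\eps$ on $N$. By Lemma \ref{block volume}, $\widehat g_\eps \leq \widehat g_1$, so the diameters are uniformly bounded. For each $r$, at least one of $\sigma(r)$ and $\sigma(-r)$ equals $\eps$, so
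\[
\Vol(N,\widehat g_\eps) \leq 121\eps \big[ \Vol(B_0) + \Vol(B_1) + 4\Vol(S)\Vol(M,g_1) \big].
\]

Suppose $\gamma$ is a closed geodesic of $\widehat g_\eps$ of length less than $\ell$. Extend $r$ to a $1$-Lipschitz function on $N$ that is constant on each outer piece. Then, $\gamma$ lies in one of the sets $\{r < -1\}$, $\{r > 1\}$, or $\{|r| < 2\}$.

Each of the first two sets is isometric to an open subset of a Riemannian product $(M,g_\eps) \times B_i^+$. If $\gamma$ lies there, Proposition \ref{robust} shows that its projection to $M$ is constant. It is then a closed geodesic of $B_i^+$, contrary to the choice of $\ell$.

If $\gamma$ lies in the third set, we apply Proposition \ref{robust} to each copy of $M$ in turn, taking $B$ to consist of the remaining factors. Both projections of $\gamma$ to $M$ are constant. Thus, $\gamma$ is a closed geodesic of the product $S \times (-2,2)$ and has length at least $2\pi$, another contradiction.

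We conclude that $\Lambda(\widehat g_\eps) \geq \ell$. Since $\ell$ does not depend on $\eps$, the metrics $\ell^{-2}\widehat g_\eps$ have the required properties as $\eps \to 0$.
\end{proof}

\begin{remark}\label{not spin}
By \eqref{deck}, each core torus in $M$ has self-intersection number $\pm 3$, so $M$ is not spin. Any manifold containing $M$ with trivial normal bundle, as $N$ does, also fails to be spin. No other choice of $B_0$ and $B_1$ could therefore make $N$ a sphere.
\end{remark}

\end{document}
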